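\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\bC}{\mathbf C}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Generic global uniqueness for anisotropic elastic waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the recovery of all $21$ components of a stiffness tensor, together with the density, from boundary measurements of elastic waves. We work with media in which the fastest wave is separated from the two others. We prove that a generic smooth medium, whose fast rays are simple in one direction and whose anisotropy satisfies an explicit algebraic condition, is determined among all smooth media with the same boundary jets. No smallness or convexity is assumed, and the measurement lasts one crossing time of the fastest wave. For longer measurements we also obtain uniqueness on open sets of media, which include the small perturbations of a generic homogeneous crystal. The proof adds a forward and a backward distorted plane wave and derives an elliptic system for the unknown coefficients on their common front.
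\end{abstract}

\maketitle

\section{Introduction}

The inverse problem of elastodynamics asks whether the stiffness tensor $\bC(x)$ and the density $\rho(x)$ in
\[
Pu:=\rho\,\p_t^2u-\dv(\bC\nabla u)=0
\]
are determined by displacements and tractions measured on the boundary of a body. For a general anisotropic body there are $22$ unknown functions. The Boundary Control method, which solves the scalar problem, does not apply: there are three wave speeds, their multiplicities vary, and the required unique continuation theorem is not available. To our knowledge, interior uniqueness for general anisotropy has been known only when both media are piecewise analytic. It has been open even for small smooth perturbations of a homogeneous medium.

Oksanen, Rakesh and Salo \cite{ORS} recently used distorted plane waves to solve the Lorentzian Calder\'on problem when one of the metrics is close to the Minkowski metric. Starting from their approach, we prove uniqueness for anisotropic elasticity near generic homogeneous media, and also for generic media that are far from homogeneous.

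\subsection{Statement of the results}

Let $\B\subset\R^3$ be a closed ball and let $\Omega$ be a connected smooth domain with $\ol\Omega\subset\B^\circ$. A \emph{stiffness tensor} $\bC$ is a positive definite symmetric operator on symmetric $3\times3$ matrices, extended by zero to antisymmetric ones. Its Christoffel matrix is defined by $\Gamma(\xi)a=\bC(a\otimes\xi)\xi$.

A \emph{medium} is a pair $m=(\bC,\rho)$ of class $C^{10}$ on $\B$, with $\rho>0$, such that
\begin{equation}\label{separated}
\text{the largest eigenvalue of $\Gamma(x,\xi)$ is simple for all $\xi\ne0$.}
\end{equation}
This is the usual assumption that the quasi-pressure wave is separated. Nothing is assumed about the two shear waves. We write the largest eigenvalue as $\rho(x)H(x,\xi)^2$ with $H>0$. The \emph{rays} are the projections of the bicharacteristics of $H$ in $\{H=1\}$.

The Dirichlet-to-Neumann map is
\[
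\Lambda^T_mf=(\bC\nabla u)\nu|_{\p\Omega\times(0,T)},
\]
where $Pu=0$ in $\Omega\times(0,T)$, $u=f$ on $\p\Omega\times(0,T)$, and $u$ and $f$ vanish near $t=0$. We say that $m'$ \emph{matches $m$ in time $T$} if
\[
m'=m\text{ in }\B\setminus\Omega\qquad\text{and}\qquad\Lambda^T_{m'}=\Lambda^T_m .
\]
Two conditions will be imposed on $m$, and neither of them on $m'$.

\begin{Definition}\label{def_simple}
A smooth medium is \emph{simple in time $T$} if there are a closed planar disc $D$ and $\ell\le T$ such that the rays leaving $D$, with covector conormal to $D$, define an embedding $D\times[0,\ell]\to\B^\circ$ whose image contains $\ol\Omega$ in its interior.
\end{Definition}

\begin{Definition}\label{def_nondeg}
A stiffness tensor is \emph{nondegenerate} if
\begin{enumerate}
\item[(i)] $\det(\lambda I-\Gamma(\xi))$ is irreducible in $\R[\lambda,\xi]$, and
\item[(ii)] there is no nonzero real cubic form whose Hessian at $\xi$ commutes with $\Gamma(\xi)$ for all $\xi$.
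\end{enumerate}
A medium is nondegenerate if $\bC(x)$ is nondegenerate for every $x\in\B$.
\end{Definition}

Nondegenerate tensors form an open set whose complement lies in a proper algebraic set. Every non-isotropic tensor of cubic symmetry satisfying \eqref{separated} is nondegenerate, see Lemma \ref{lem_generic}. Let $\mathcal A_T$ be the set of smooth nondegenerate media that are simple in time $T$. It is open in $C^\infty(\B)$. Our first result is global.

\begin{Theorem}\label{thm_generic}
There is a residual, hence dense, subset of $\mathcal A_T$ with the following property. If $m$ belongs to this subset and a smooth medium $m'$ matches $m$ in time $T$, then $m'=m$.
\end{Theorem}

The second result gives open sets of uniquely determined media. It uses a condition of Herglotz type: for some $\alpha\in\R$,
\begin{equation}\label{herglotz}
\alpha\rho+x\cdot\nabla\rho>0,\qquad(2-\alpha)\bC-x\cdot\nabla\bC>0\qquad\text{in }\ol\Omega .
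\end{equation}
Let $\mathcal K_N$ be the set of media with $C^{10,1}(\B)$ norm at most $N$ such that $\rho$, $\bC$ and the gap between the two largest eigenvalues of $\Gamma(x,\xi)$, $|\xi|=1$, are bounded below by $1/N$. Every smooth medium lies in some $\mathcal K_N$.

\begin{Theorem}\label{thm_semiglobal}
Let $m_0$ be a real analytic nondegenerate medium that is simple in some time and satisfies \eqref{herglotz}. There is $T>0$ such that for every $N$ the medium $m_0$ has a neighborhood $\mathcal U$ in $C^\infty(\B)$ with the following property. If $m\in\mathcal U$ and $m'\in\mathcal K_N$ matches $m$ in time $T$, then $m'=m$.
\end{Theorem}

For each $N$, these neighborhoods form an open dense subset of the simple nondegenerate media satisfying \eqref{herglotz}. A constant medium satisfies \eqref{herglotz}, and it is simple if $\B$ is large. Extending media from $\ol\Omega$ to $\B$, we obtain the following special case.

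\begin{Corollary}
Let $m_0$ be a constant nondegenerate medium. There are $k$, $T$ and $\eps>0$ such that the following holds. If $m,m'$ are smooth media on $\ol\Omega$ within distance $\eps$ of $m_0$ in $C^k(\ol\Omega)$, they agree to infinite order on $\p\Omega$, and $\Lambda^T_m=\Lambda^T_{m'}$, then $m=m'$.
\end{Corollary}

Both theorems will be derived from a rigidity result in which only one of the media is analytic.

\begin{Theorem}\label{thm_analytic}
Let $m\in\mathcal A_T$ be real analytic. If a medium $m'$ matches $m$ in time $T$, then $m'=m$.
\end{Theorem}

\begin{Remark}
There is no gauge freedom in these statements. We do not prove that \emph{every} medium in $\mathcal A_T$ is uniquely determined. Isotropic and transversely isotropic tensors violate Definition \ref{def_nondeg}(i), so they are allowed as values of $m'$ but not of $m$.
\end{Remark}

\subsection{Previous literature}

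For isotropic media, the wave speeds were recovered by Rachele \cite{Ra} under simplicity assumptions and by Stefanov, Uhlmann and Vasy \cite{SUV} under a convex foliation condition. Homogeneous Lam\'e systems are rigid among isotropic ones \cite{ISY}. Global uniqueness in the isotropic class has recently been announced in \cite{OAI,DDDZ}.

Much less is known in the anisotropic case. C\^arstea, Nakamura and Oksanen \cite{CNO} treat piecewise homogeneous and piecewise analytic media. Some of the parameters of a transversely isotropic medium are recovered in \cite{dHUV}. Lassas, Ma, Oksanen, Salo and Zhai \cite{LMOSZ} study the linearized problem for an anisotropic perturbation of an isotropic background. Ilmavirta, Salo, Schl\"uter and Windisch \cite{ISSW} determine a generic stiffness tensor and density at the boundary. The idea that an irreducible slowness polynomial lets the fastest wave carry information on the whole tensor is due to de Hoop, Ilmavirta, Lassas and V\'arilly-Alvarado \cite{dHILV}.

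From \cite{ORS} we take the comparison of distorted plane waves along their fronts, and the use of finitely many directions subject to a spanning condition. Definition \ref{def_simple} is modeled on the directional simplicity in that work. The weighted estimate of \cite{ORS}, also used in \cite{FO}, exploits that the unknown is compactly supported in time, and it is of no help here.

In its place we join a forward wave to a backward wave so that their singularities cancel, a device used for potentials by Rakesh and Salo \cite{RS}. An energy identity of Blagoveshchenskii type (see \cite{KKL}) shows that the cancellation persists in the unknown medium, with the same bounds on all time derivatives. The main new observation is that this forces the unknown coefficients to solve an overdetermined elliptic system. We prove that its solutions are analytic by adapting Kato's proof \cite{Ka} of the theorem of Morrey \cite{Mo}. Neither unique continuation for $P$ nor the inversion of a ray transform is needed. The passage from analytic to generic coefficients is in the spirit of Stefanov and Uhlmann \cite{SU}.

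\subsection{Organization of article}

Section \ref{sec_main} proves Theorem \ref{thm_analytic} from six propositions. Two of them, on energy and travel times, are proved in Section \ref{sec_energy}. Section \ref{sec_waves} treats the plane waves, and Section \ref{sec_analytic} the analytic regularity. Theorems \ref{thm_generic} and \ref{thm_semiglobal} are proved in Section \ref{sec_generic}. Appendix \ref{sec_algebra} contains the algebra of nondegenerate tensors.

\section{Proof of Theorem \ref{thm_analytic}}\label{sec_main}

Throughout Sections \ref{sec_main}--\ref{sec_waves}, $m$ is smooth and simple in time $T$, and $m'$ matches $m$ in time $T$. Analyticity and nondegeneracy are assumed only where stated. Primes refer to $m'$.

We have
\[
\rho H(x,\xi)^2=\max_{|a|=1}\bC(a\otimes\xi):(a\otimes\xi),
\]
a maximum of positive definite quadratic forms in $\xi$. Together with \eqref{separated}, this shows that $H$ is the dual norm of a strongly convex reversible Finsler metric. Its unit speed geodesics are the rays.

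Let $y\in\R^2$ be coordinates on $D$. For $\eta\in\R^2$ in a small open disc centered at the origin, let $\varphi_\eta$ solve
\[
H(x,\nabla\varphi_\eta)=1,\qquad\varphi_\eta|_D=\eta\cdot y,
\]
and increase along the rays of Definition \ref{def_simple}. There are a connected compact smooth domain $M$ with $\ol\Omega\subset M^\circ$, and $\delta>0$, such that all $\varphi_\eta$ are smooth near $M$ and $\delta\le\varphi_\eta\le T-\delta$ on $M$. The function $\p_\eta\varphi_\eta$ is constant along rays and equals $y$ on $D$, so its gradient has rank two. After shrinking the disc,
\begin{equation}\label{injective}
\eta\mapsto\nabla\varphi_\eta(x)\text{ is injective for each }x\in M.
\end{equation}
We write $E=M\setminus\Omega$, and we omit $\eta$ when it is fixed.

Put $s=t-\varphi(x)$ and $g=\nabla\varphi$. Then
\begin{equation}\label{QLR}
P\big(v(x,t-\varphi(x))\big)=Q\p_s^2v+L\p_sv+Rv,
\end{equation}
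where
\[
Q=\rho-\Gamma(g),\qquad Lb=\dv(\bC(b\otimes g))+(\bC\nabla b)g,\qquad Rb=-\dv(\bC\nabla b).
\]
The matrix $Q$ has a one-dimensional kernel. If $Qb=0$, then
\begin{equation}\label{transport}
b\cdot Lb=\dv\big(\bC(b\otimes g)b\big)=\dv(\rho|b|^2Z),\qquad Z=\nabla_\xi H(x,g).
\end{equation}
The integral curves of $Z$ are rays, and $Z\varphi=1$.

A solution in $M\times\R$ is called \emph{forward} if it vanishes for $t\ll0$, and \emph{backward} if it vanishes for $t\gg0$. Solutions are distributions in $t$ with values in $H^1(M)$. The Dirichlet problem is uniquely solvable in both classes, and its solution operators commute with convolution in $t$. We use the norms
\[
\norm{V}_{(k)}=\sum_{i=0}^k\ \operatorname*{ess\,sup}_{-\delta<t<T+\delta}\big(\norm{\p_t^iV}_{H^1(M)}+\norm{\p_t^{i+1}V}_{L^2(M)}\big).
\]

The first step is to construct a forward and a backward wave for $m$ whose sum is regular.

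\begin{Proposition}\label{prop_waves}
There are smooth vector fields $b_j$ on $M$, with $b_0=0$ and $b_1$ nowhere zero, such that
\begin{equation}\label{recursion}
Qb_1=0,\qquad Qb_{j+2}+Lb_{j+1}+Rb_j=0\quad(j\ge0).
\end{equation}
For $K\ge20$, let $U_K^+$ and $U_K^-$ be the forward and backward solutions of $PU=0$ with Dirichlet data $1_{\{\pm s>0\}}\sum_{j\le K}b_js^j/j!$ on $\p M$. Let $V_K=U_K^++U_K^-$.
\begin{enumerate}
\item[(a)] $U_K^\pm=0$ for $\pm s<0$, and $\p_t^jV_K=b_j$ on $\{s=0\}$ for $j\le K-15$.
\item[(b)] $\norm{U_K^+}_{(0)}$ and $\norm{U^+_{K+1}-U^+_K}_{(K-1)}$ are finite, and
\[
\norm{V_K}_{(K-1)}\le CK\max_{j\le K}\norm{b_j}_{C^2(M)}.
\]
The constant $C$ is locally uniform in $m$, and each $b_j$ depends continuously on $m$ in $C^\infty$.
\item[(c)] If $m$ is analytic, then for each $k$ there is $A$ with $\norm{b_j}_{C^k(M)}\le A^jj!$ for all $j$.
\end{enumerate}
\end{Proposition}

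The next result transfers regularity in time to the unknown medium.

\begin{Proposition}\label{prop_transfer}
Let $U^+$ be a forward and $U^-$ a backward solution of $PU=0$, whose Dirichlet data on $\p M$ vanish for $t<\delta$ and for $t>T-\delta$, respectively. Let $U'^\pm$ be the solutions for $m'$ with the same data. Then $U'^\pm=U^\pm$ in $E\times(-\delta,T+\delta)$, and
\[
\norm{U'^++U'^-}_{(k)}\le C\norm{U^++U^-}_{(k)}\qquad\text{for all }k\geq 0.
\]
The constant depends only on $M$ and on upper and lower bounds for the two media.
\end{Proposition}

Let $d'$ be the distance in $M$ defined by the Finsler metric of $m'$. The unknown medium offers no shortcuts.

\begin{Proposition}\label{prop_shortcut}
If $y_0,y_1\in E$, then $\varphi(y_1)-\varphi(y_0)\le d'(y_0,y_1)$.
\end{Proposition}

We may therefore define a Lipschitz function on $M$ by
\begin{equation}\label{def_phi}
\varphi'=\min(\psi,T-\delta/2),\qquad\psi(x)=\min_{y\in E}\big(\varphi(y)+d'(y,x)\big).
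\end{equation}
It satisfies $\varphi'=\varphi$ in $E$ and $H'(x,\nabla\varphi')\le1$ almost everywhere. By finite speed of propagation (Lemma \ref{lem_speed}),
\begin{equation}\label{supports}
U_K'^+=0\text{ for }t<\varphi',\qquad U_K'^-=0\text{ for }t>\varphi'.
\end{equation}
Let $V_K'=U_K'^++U_K'^-$, and fix a compact neighborhood $M_1\subset M^\circ$ of $\ol\Omega$. Since $\dv(\bC'\nabla\p_t^kV_K')=\rho'\p_t^{k+2}V_K'$, interior elliptic regularity up to $H^7\subset C^5$ and Proposition \ref{prop_transfer} give
\begin{equation}\label{interior}
\norm{\p_t^kV_K'}_{C^5(M_1\times[0,T])}\le C\norm{V_K}_{(K-1)},\qquad k\le K-15 .
\end{equation}
The constant is independent of $k$ and $K$, and it is uniform for $m'\in\mathcal K_N$.

Thus a regular solution $V_K'$ splits into two solutions that lie on opposite sides of the front $\{t=\varphi'\}$. The consequences are as follows.

\begin{Proposition}\label{prop_front}
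The function $\varphi'$ is of class $C^5$ in $M^\circ$ and solves $H'(x,\nabla\varphi')=1$.
\begin{enumerate}
\item[(a)] The functions $w_j(x)=\p_t^jV_K'(x,\varphi'(x))$ do not depend on $K\ge j+20$. We have $w_0=0$, $w_1$ is nowhere zero, and the $w_j$ satisfy \eqref{recursion} with the operators $Q',L',R'$ defined by $m'$ and $\varphi'$.
\item[(b)] If $m$ is analytic, then $\norm{w_j}_{C^5(M_1)}\le A^jj!$ for some $A$.
\item[(c)] For each $p\in\ol\Omega$, the covectors $\nabla\varphi_\eta'(p)$ fill a nonempty open subset of $\{\xi:H'(p,\xi)=1\}$.
\end{enumerate}
\end{Proposition}

We now read \eqref{recursion} as a system of equations for the medium. Take finitely many parameters $\eta_\alpha$, write $g^\alpha=\nabla\varphi'_{\eta_\alpha}$, and let $w_j^\alpha$ be the corresponding functions $w_j$. Put
\begin{equation}\label{unknowns}
u=\big(\bC',\rho',(g^\alpha,w_1^\alpha)_\alpha\big),\qquad Y_j=(w_{j+1}^\alpha,\nabla w_j^\alpha)_\alpha\quad(j\ge1).
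\end{equation}
Dropping $\alpha$, we have
\begin{gather*}
\operatorname{curl}g=0,\qquad\nabla(Q'w_1)=0,\\
\dv(\bC'(w_1\otimes g))=-(\bC'\nabla w_1)g-Q'w_2 .
\end{gather*}
In the last equation we regard $\nabla w_1$ and $w_2$ on the right as components of $Y_1$. We also add the equation stating that the gradient of $w_1$ is a component of $Y_1$. The resulting system has the form
\begin{equation}\label{sys1}
F_1(u)\nabla u=F_2(u)Y_1 .
\end{equation}

Next write $Y_j=(z,W)$. Then $\nabla z$ is a component of $Y_{j+1}$, the rows of $W$ are curl free, and $\dv(\bC'W)=Q'w_{j+2}+L'w_{j+1}$. These equations have the form
\begin{equation}\label{sys2}
F_3(u)\nabla Y_j=F_4(u)(\nabla u,Y_j)+F_5(u)Y_{j+1},\qquad j\ge1 .
\end{equation}
Here $F_4(u)$ is bilinear and the other $F_i(u)$ are linear. All of them are polynomial in $u$ and independent of $j$.

We call the system \emph{elliptic at $p$} if the maps $v\mapsto F_i(u(p))(v\otimes\zeta)$, $i=1,3$, are injective for all $\zeta\in\R^3\setminus0$. For $i=3$ this always holds. Indeed, an element of the kernel has $z=0$ and $W=a\otimes\zeta$ with $\Gamma'(\zeta)a=0$.

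For $i=1$, an element $(\dot\bC,\dot\rho,\dot g^\alpha,\dot w_1^\alpha)$ of the kernel has $\dot w_1^\alpha=0$ and $\dot g^\alpha=\mu_\alpha\zeta$. Write $a_\alpha=w_1^\alpha(p)$, $\xi_\alpha=g^\alpha(p)$ and $(\bC,\rho)=m'(p)$. The remaining equations are
\begin{equation}\label{symbol}
\begin{gathered}
\dot\bC(a_\alpha\otimes\xi_\alpha)\zeta+\mu_\alpha\Gamma(\zeta)a_\alpha=0,\\
\dot\rho\,a_\alpha-\dot\bC(a_\alpha\otimes\xi_\alpha)\xi_\alpha=\mu_\alpha\big(\bC(a_\alpha\otimes\zeta)\xi_\alpha+\bC(a_\alpha\otimes\xi_\alpha)\zeta\big).
\end{gathered}
\end{equation}

\begin{Proposition}\label{prop_symbol}
Let $(\bC,\rho)$ be a constant nondegenerate medium, and let $O$ be a nonempty open subset of $\{H=1\}$. There are finitely many $\xi_\alpha\in O$ such that, for any nonzero $a_\alpha\in\ker(\rho-\Gamma(\xi_\alpha))$ and any $\zeta\ne0$, the equations \eqref{symbol} imply $\dot\bC=0$, $\dot\rho=0$ and $\mu_\alpha=0$.
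\end{Proposition}

The last ingredient is a regularity theorem for the infinite system.

\begin{Proposition}\label{prop_analytic}
Let $u$ and $Y_j$, $j\ge1$, be $C^3$ functions on a ball centered at $p$, with $\norm{Y_j}_{C^3}\le A^jj!$. Suppose that they solve a system of the form \eqref{sys1}--\eqref{sys2} that is elliptic at $p$. Then $u$ is real analytic near $p$.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{thm_analytic}]
Let $G$ be the interior of $\{x\in M^\circ:m'(x)=m(x)\}$. It contains $M^\circ\setminus\ol\Omega$. Suppose that $p\in M^\circ$ is a boundary point of $G$. Then $p\in\ol\Omega$ and $m'(p)=m(p)$, so $m'(p)$ is nondegenerate.

By Propositions \ref{prop_front}(c) and \ref{prop_symbol}, we can choose the $\eta_\alpha$ so that \eqref{sys1}--\eqref{sys2} is elliptic at $p$. By Propositions \ref{prop_front}(b) and \ref{prop_analytic}, $m'$ is analytic in a ball centered at $p$. This ball meets $G$ and $m$ is analytic, so $m'=m$ in the ball. Hence $p\in G$, a contradiction. Since $M^\circ$ is connected, $G=M^\circ$.
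\end{proof}

\section{Energy and travel times}\label{sec_energy}

We begin with two elementary facts.

\begin{Lemma}\label{lem_speed}
Let $\phi$ be Lipschitz in $M$ with $H(x,\nabla\phi)\le1$ almost everywhere. If the source and the Dirichlet data of a forward solution vanish for $t<\phi$, then so does the solution. The same holds for backward solutions and $t>\phi$, and for $m'$ in place of $m$.
\end{Lemma}

\begin{proof}
After mollifying in $t$ and subtracting a small constant from $\phi$, we may assume that the solution $u$ is smooth in $t$. Let $e=\rho|u_t|^2+\bC\nabla u:\nabla u$. By the Cauchy--Schwarz inequality and $\Gamma(\nabla\phi)\le\rho$, we have $2|\bC\nabla u:(u_t\otimes\nabla\phi)|\le e$. If $\theta\ge0$ is nonincreasing and supported in $(-\infty,0)$, then
\[
\frac d{dt}\int_M\theta(t-\phi)e\,dx=\int_M\theta'(t-\phi)\big(e+2\,\bC\nabla u:(u_t\otimes\nabla\phi)\big)dx\le0 .
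\]
Hence $u_t=0$, and so $u=0$, for $t<\phi$. The backward case follows by reversing time.
\end{proof}

\begin{Lemma}\label{lem_glue}
Let $u$ and $u'$ be forward solutions for $m$ and $m'$ with the same Dirichlet data on $\p M$ and the same source, supported outside $\ol\Omega$. If the data and the source vanish for $t<t_0$, then $u'=u$ in $E\times(-\infty,t_0+T)$. The analogous statement holds for backward solutions.
\end{Lemma}

\begin{proof}
Replace $u$ in $\Omega$ by the forward solution for $m'$ with Dirichlet data $u|_{\p\Omega}$. Since $\Lambda^T_{m'}=\Lambda^T_m$, the tractions from the two sides of $\p\Omega$ agree for $t<t_0+T$. For these times the new function solves the problem that defines $u'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_transfer}]
The first claim follows from Lemma \ref{lem_glue}. Let $\theta\in C_c^\infty(\R)$ be supported very close to $0$, and put $u^\pm=\theta*U^\pm$ and $u'^\pm=\theta*U'^\pm$. For two solutions of the homogeneous equation, the energy product
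\[
\mathcal E(u,w)(t)=\int_M(\rho\,u_t\cdot w_t+\bC\nabla u:\nabla w)\,dx
\]
satisfies
\[
\frac d{dt}\mathcal E(u,w)=\int_{\p M}\big((\bC\nabla u)\nu\cdot w_t+(\bC\nabla w)\nu\cdot u_t\big)dS .
\]
For $u,w\in\{u^+,u^-\}$, the right hand side is unchanged when we pass to $m'$.

At $t=0$ we have $u^+=u'^+=0$. Integrating from $0$ shows that $\mathcal E(u^+,u^\pm)=\mathcal E'(u'^+,u'^\pm)$. At $t=T$ we have $u^-=u'^-=0$. Integrating from $T$ shows that $\mathcal E(u^-,u^-)=\mathcal E'(u'^-,u'^-)$. Thus $u^++u^-$ and $u'^++u'^-$ have the same energy.

They also agree in $E$. By Korn's inequality, the energy and the $L^2(E)$ norm control the $H^1(M)$ norm. It remains to let $\theta$ be the $i$th derivative of an approximate identity, for each $i\le k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_shortcut}]
Suppose that the inequality fails. By continuity we may assume that $y_0,y_1\notin\ol\Omega$. Divide a shortest path from $y_0$ to $y_1$ into finitely many arcs. We can arrange that each arc either lies in $E$, or is an interior subarc that lies in $M^\circ$ and has endpoints outside $\ol\Omega$. Along an arc in $E$, the function $\varphi$ increases by at most the length. So an arc of the second kind violates the inequality.

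Renaming its endpoints, we obtain a ray $\gamma:[0,\tau]\to M^\circ$ of $m'$ from $y_0$ to $y_1$ with
\[
\tau<\varphi(y_1)-\varphi(y_0)<T .
\]
It remains minimizing when slightly prolonged. Hence near $\gamma$ there is a solution $\phi$ of $H'(x,\nabla\phi)=1$ with $\phi(\gamma(r))=r$, namely the distance from a slightly earlier point minus a constant.

Define $Q',L'$ using $\phi$, and let $\eps>0$ be small. By \eqref{transport} we can solve $Q'a_1=0$ and $Q'a_2+L'a_1=0$, with $a_1\ne0$ on $\gamma$ and with $a_1,a_2$ supported in a tube of rays of width $\eps$ around $\gamma$. Let $h(s)=\lambda^{-2}e^{i\lambda s}\chi(s)$, where $\chi\in C_c^\infty((-\eps,\eps))$ and $\chi(0)=1$. Put
\[
v=\theta(t)\big(a_1\p_sh+a_2h\big)\big|_{s=t-\phi},
\]
where $\theta$ is smooth, $\theta=0$ for $t<-\eps$ and $\theta=1$ for $t>0$.

By \eqref{QLR}, $P'v=f+O(\lambda^{-1})$ in $L^2$ for $t<\tau+\eps$. Here $f$ is supported within distance $O(\eps)$ of $(y_0,0)$. The forward solution $u'$ with source $f$ and zero Dirichlet data thus differs from $v$ by $O(\lambda^{-1})$ in energy. Since $|v_t|$ is of size one near $(y_1,\tau)$, for large $\lambda$ the function $u'$ does not vanish identically in the $\eps$-neighborhood of this point.

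By Lemma \ref{lem_glue}, $u'$ agrees there with the corresponding solution for $m$. By Lemma \ref{lem_speed}, the latter vanishes for $t<\varphi(x)-\varphi(y_0)-C\eps$. For small $\eps$ this is a contradiction.
\end{proof}

\section{Plane waves and eikonal solutions}\label{sec_waves}

\begin{proof}[Proof of Proposition \ref{prop_waves}]
We use the progressing wave construction, cf.\ \cite{Lu}. Let $(y,r)\in D\times[0,\ell]$ be ray coordinates, so that $Z=\p_r$. Let $a$ be a smooth unit vector field spanning $\ker Q$. Let $Q^\dagger$ be the inverse of $Q$ on $a^\perp$, extended by $Q^\dagger a=0$. Put $b_{-1}=b_0=0$, and for $j\ge0$ define $b_{j+1}=\beta_{j+1}a+b_{j+1}^\perp$ by
\begin{equation}\label{construct}
\begin{gathered}
b_{j+1}^\perp=-Q^\dagger(Lb_j+Rb_{j-1}),\\
\big(2\rho\,\p_r+\dv(\rho Z)\big)\beta_{j+1}=-a\cdot(Lb_{j+1}^\perp+Rb_j).
\end{gathered}
\end{equation}
The initial conditions on $D$ are $\beta_1=1$ and $\beta_j=0$ for $j\ge2$. By \eqref{transport}, the second equation says that $a\cdot(Lb_{j+1}+Rb_j)=0$. Hence \eqref{recursion} holds, and $b_1\neq0$.

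(a) and (b): Let $v_K=\sum_{j\le K}b_js^j/j!$. Then
\[
Pv_K=\frac{s^{K-1}}{(K-1)!}(Lb_K+Rb_{K-1})+\frac{s^K}{K!}Rb_K .
\]
Since $v_K=0$ on $\{s=0\}$ and $Qb_1=0$, we have $P(1_{\{\pm s>0\}}v_K)=1_{\{\pm s>0\}}Pv_K$. This source has $K-1$ locally bounded time derivatives. Therefore
\[
U_K^\pm=1_{\{\pm s>0\}}v_K+r_K^\pm,
\]
where $r_K^\pm$ has zero Dirichlet data. It vanishes for $\pm s<0$ by Lemma \ref{lem_speed}, and the energy estimate gives $\norm{r_K^\pm}_{(K-1)}\le CK\max_{j\le K}\norm{b_j}_{C^2}$. Claims (a) and (b) follow, because $V_K=v_K+r_K^++r_K^-$ and $v_{K+1}-v_K=b_{K+1}s^{K+1}/(K+1)!$.

(c): Let $n(r)$ be the Minkowski functional of a thin convex neighborhood of $[0,\ell]$ in $\mathbb C$. For $(y,r)\in\mathbb C^3$, put
\[
d(y,r)=1-n(r)-\eps^{-1}\operatorname{dist}(y,D).
\]
If the neighborhood is thin and $\eps$ is small, all the coefficients in \eqref{construct} are bounded and holomorphic in $\{d>0\}$. If $f$ is holomorphic there and $|f|\le d^{-j}$, then
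\[
|\nabla f|\le C(j+1)d^{-j-1},\qquad\Big|\int_0^rf(y,r')\,dr'\Big|\le\frac C{j-1}d^{1-j}\quad(j\ge2).
\]
The first bound is Cauchy's estimate. The second follows from $d(y,\theta r)=d(y,r)+(1-\theta)n(r)$ and $|r|\le Cn(r)$.

Suppose that $|b_i|\le A^ii!\,d^{-i}$ for $i\le j$, where $A\ge1$. Then $|b^\perp_{j+1}|\le CA^j(j+1)!\,d^{-j-1}$. The right hand side of the transport equation in \eqref{construct} is then bounded by $CA^j(j+2)!\,d^{-j-2}$. Integrating, we get $|\beta_{j+1}|\le CA^j(j+1)!\,d^{-j-1}$. The constant is independent of $j$ and $A$, so the induction closes for large $A$. As $d$ is bounded below near $D\times[0,\ell]$, (c) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_front}]
We omit $K$ when it is fixed. Proposition \ref{prop_transfer} with $U^-=0$ shows that $U'^+$ has finite energy. By \eqref{supports},
\[
U'^+=1_{\{t>\varphi'\}}V'.
\]
Since $U'^+\in H^1$ and $V'$ is continuous, $V'(x,\varphi'(x))=0$.

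Let $b(x)=\p_tV'(x,\varphi'(x))$ and $O=\{x\in M^\circ:b(x)\ne0\}$. The function $b$ is continuous and equals $b_1$ in $E$. So $O$ is open and contains $E\cap M^\circ$. By the implicit function theorem, $\varphi'$ is $C^5$ in $O$. There \eqref{QLR} applies, and the equations $P'U'^+=0$ and $P'V'=0$ give
\[
Q'b=0,\qquad Q'\p_t^2V'(x,\varphi'(x))+L'b=0 .
\]
The first identity and $H'(x,\nabla\varphi')\le1$ imply that $H'(x,\nabla\varphi')=1$ in $O$. In particular $\varphi'$ has no maximum in $O$, so $\varphi'=\psi<T-\delta/2$ there. Taking the inner product of the second identity with $b$ and using \eqref{transport}, we obtain
\begin{equation}\label{flux}
\dv(\rho'|b|^2Z')=0\quad\text{in }O .
\end{equation}

Let us show that $O=M^\circ$. Take $x\in\Omega$. By \eqref{def_phi} and Proposition \ref{prop_shortcut}, there is a unit speed path $\gamma$ in $\ol\Omega$ from a point of $\p\Omega$ to $x$ along which $\psi$ increases at unit rate. As long as $\gamma$ stays in $O$, it is an integral curve of $Z'$, by strict convexity.

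By \eqref{flux}, the quantity $\rho'|b|^2J$ is constant along this part of $\gamma$, where $J$ is the Jacobian of the flow of $Z'$. This flow is the projection of the Hamilton flow of $H'$, started from the graph of $\nabla\varphi'$ near $\gamma(0)$. Hence $J$ is bounded above and $|b|$ is bounded below. It follows that $\gamma$ never leaves $O$, and $x\in O$.

(a) and (b): By Propositions \ref{prop_waves}(b) and \ref{prop_transfer}, the solution $U'^+_{K+1}-U'^+_K$ has finite $\norm{\,\cdot\,}_{(K-1)}$ norm. It is therefore as regular as the function in \eqref{interior}. It vanishes for $t<\varphi'$, so its time derivatives of order at most $K-15$ vanish on the front. Thus $w_j$ is independent of $K$.

Differentiating \eqref{QLR} in $s$ at $s=0$ gives the recursion. For (b), use \eqref{interior} with $K=j+20$ and Proposition \ref{prop_waves}(b), (c).

(c): Suppose that $\nabla\varphi'_\eta(p)=\nabla\varphi'_{\tilde\eta}(p)$. The gradients then agree along the common backward ray from $p$. This ray reaches $E$, since $\varphi'_\eta$ decreases along it at unit rate. In $E$ we have $\varphi'_\eta=\varphi_\eta$, so \eqref{injective} gives $\eta=\tilde\eta$.

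Next let $\eta_k\to\eta$, and let $\xi$ be a limit point of $\nabla\varphi'_{\eta_k}(p)$. By \eqref{def_phi}, $\varphi'_{\eta_k}\to\varphi'_\eta$ uniformly. Hence $\varphi'_\eta$ decreases at unit rate along a short backward ray from $(p,\xi)$, and strict convexity gives $\xi=\nabla\varphi'_\eta(p)$.

Thus $\eta\mapsto\nabla\varphi'_\eta(p)$ is a continuous injection from a disc into a surface. Its image is open by invariance of domain.
\end{proof}

\section{Analytic regularity}\label{sec_analytic}

In this section we prove Proposition \ref{prop_analytic}. Shrink the ball so that the system is elliptic in all of it. If $u$ and all $Y_j$ are in $H^k_{\rm loc}$ with $k\ge3$, then elliptic regularity for \eqref{sys1} gives $u\in H^{k+1}_{\rm loc}$, and then \eqref{sys2} gives $Y_j\in H^{k+1}_{\rm loc}$. So all these functions are smooth.

Let $\eps>0$. Dilating a small ball around $p$, we may assume that the functions are smooth on the closed unit ball $B$, that $p=0$, and that $\norm{u-u(0)}_{H^2(B)}\le\eps$. The dilation multiplies $F_2$ and $F_5$ by a factor less than one. The constants below do not depend on this factor.

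Let $\norm{\,\cdot\,}$ be a multiple of the $H^2(B)$ norm that is submultiplicative. Fix $\chi\in C_c^\infty(B^\circ)$ with $\chi=1$ near $0$. Following \cite{Ka}, put
\[
\mu_n(f)=\max_{|\alpha|=n}\norm{\chi^n\p^\alpha f}.
\]
By Plancherel's theorem and ellipticity, $\norm{\nabla v}\le C\norm{F_i(u(0))\nabla v}$ for $i=1,3$ and compactly supported $v$. Taking $v=\chi^{n+1}\p^\alpha f$ gives
\begin{equation}\label{kato}
\mu_{n+1}(f)\le C\max_{|\alpha|=n}\norm{\chi^{n+1}\p^\alpha\big(F_i(u(0))\nabla f\big)}+C(n+1)\mu_n(f).
\end{equation}

Fix an integer $J$ and $\tau\ge0$. For $j\ge0$ define
\[
[f]_j=\sum_{n=0}^{J-j}\frac{\tau^n\mu_n(f)}{(n+j)!},\qquad
\langle f\rangle_j=\sum_{n=0}^{J-j-1}\frac{\tau^{n+1}}{(n+1+j)!}\max_{|\alpha|=n}\norm{\chi^{n+1}\p^\alpha f}.
\]
Let $[f]_j^*$ be the first sum with the term $n=0$ omitted. Empty sums are zero. We have
\begin{equation}\label{products}
\begin{gathered}
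[fh]_j\le[f]_0[h]_j,\qquad\langle f\rangle_j\le C\tau[f]_{j+1},\\
\langle f\nabla h\rangle_j\le C[f]_0[h]_j^*,\qquad\langle f\nabla h\rangle_j\le C[f]_j[h]_0^* .
\end{gathered}
\end{equation}
The second inequality is immediate. The other three follow from the Leibniz rule, since $\binom nk$ is at most each of $\binom{n+j}k$, $\binom{n+1+j}k$ and $\binom{n+1+j}{k+1}$. Moreover, summing \eqref{kato} gives
\begin{equation}\label{kato2}
[f]_j^*\le C\langle F_i(u(0))\nabla f\rangle_j+C\tau[f]_j .
\end{equation}
All constants are independent of $j$, $J$ and $\tau$.

Write $S_0=[u]_0^*$ and $S_j=[Y_j]_j^*$, and suppose that $S_0\le1$. Since the $F_i$ are polynomials, $[F_i(u)]_0\le C$ and $[F_i(u)-F_i(u(0))]_0\le C(\eps+S_0)$. Insert \eqref{sys1} and \eqref{sys2} into \eqref{kato2} and use \eqref{products}. This yields
\begin{align*}
S_0&\le C(\eps+S_0)S_0+C\tau\big(1+[Y_1]_1\big),\\
S_j&\le C(\eps+S_0)S_j+CS_0[Y_j]_j+C\tau\big([Y_{j+1}]_{j+1}+[Y_j]_j\big),\qquad j\ge1 .
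\end{align*}

By assumption, $[Y_j]_j\le S_j+CA^j$. Let $0<\kappa\le\min(1,1/(2A))$ and put $\Sigma=\sum_{j=0}^J\kappa^jS_j$. Then $\sum_{j\ge1}\kappa^j[Y_j]_j\le\Sigma+C\kappa A$. Therefore
\[
\Sigma\le C(\eps+\kappa A+\Sigma)\Sigma+C\tau/\kappa\qquad\text{whenever }\Sigma\le1 .
\]
Fix $\eps$ and $\kappa$ so that $C(\eps+\kappa A)\le1/4$, and put $\sigma=\min(1,1/(4C))$. If $\Sigma\le\sigma$, then $\Sigma\le2C\tau/\kappa$.

Choose $\tau_0>0$ with $2C\tau_0/\kappa<\sigma$. The quantity $\Sigma$ is a polynomial in $\tau$ that vanishes at $\tau=0$. By continuity, $\Sigma<\sigma$ for $0\le\tau\le\tau_0$. As $J$ was arbitrary, $\mu_n(u)\le\tau_0^{-n}n!$ for all $n\ge1$. Hence $u$ is analytic in the interior of $\{\chi=1\}$. \qed

\section{Proof of Theorems \ref{thm_generic} and \ref{thm_semiglobal}}\label{sec_generic}

The set $\mathcal K_N$ is compact in $C^{10}(\B)$. If $m_n\to m$ in $C^{10}(\B)$, then $\Lambda^T_{m_n}f\to\Lambda^T_mf$ in the sense of distributions for each smooth $f$, by the energy estimate. So the relation of matching in time $T$ is closed.

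\begin{proof}[Proof of Theorem \ref{thm_generic}]
Let $\mathcal F_N$ be the set of $m\in\mathcal A_T$ that are matched in time $T$ by some $m'\in\mathcal K_N$ with $\norm{m'-m}_{C^0}\ge1/N$. By the remarks above, $\mathcal F_N$ is closed in $\mathcal A_T$. By Theorem \ref{thm_analytic} it contains no medium with polynomial coefficients, and such media are dense in $\mathcal A_T$. Hence $\mathcal F_N$ is nowhere dense. The complement of $\bigcup_N\mathcal F_N$ has the required property.
\end{proof}

For Theorem \ref{thm_semiglobal} we need a multiplier estimate of a standard kind, cf.\ \cite{AK}.

\begin{Lemma}\label{lem_multiplier}
Let $m_0$ satisfy \eqref{herglotz}. If $T$ is large, there is $C$ such that for all $m$ close to $m_0$ in $C^1$ and all $w\in C^2(\R^3\times[0,T])$ supported in $\ol\Omega\times[0,T]$,
\[
\sup_{0\le t\le T}\norm{w(t)}_{H^1}\le C\norm{Pw}_{L^2(\Omega\times(0,T))}.
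\]
\end{Lemma}

\begin{proof}
Let $\mathcal Mw=x\cdot\nabla w+\frac{3-\alpha}2w$. Integration by parts gives
\begin{multline*}
\int Pw\cdot\mathcal Mw\,dx=\frac d{dt}\int\rho\,w_t\cdot\mathcal Mw\,dx+\frac12\int(\alpha\rho+x\cdot\nabla\rho)|w_t|^2dx\\
+\frac12\int\big((2-\alpha)\bC-x\cdot\nabla\bC\big)\nabla w:\nabla w\,dx .
\end{multline*}
Let $e(t)=\mathcal E(w,w)(t)$ and $I=\int_0^T\norm{Pw}_{L^2}\,e^{1/2}dt$. By \eqref{herglotz} and Korn's inequality, $\int_0^Te\,dt\le C\sup e+CI$, with $C$ independent of $T$. The energy identity gives $\sup e\le\inf e+CI$. For large $T$ these imply $\sup e\le C_TI$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_semiglobal}]
Choose $T$ so that $m_0\in\mathcal A_T$ and Lemma \ref{lem_multiplier} applies. If the theorem fails, there are $m_n\to m_0$ in $C^\infty$ and $m_n'\in\mathcal K_N$ such that $m_n'$ matches $m_n$ and
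\[
\eps_n:=\norm{m_n'-m_n}_{H^1}>0 .
\]
Every limit point of $m_n'$ in $C^{10}$ matches $m_0$. By Theorem \ref{thm_analytic}, $m_n'\to m_0$ in $C^{10}$.

Let $u^0,Y_j^0$ be the functions \eqref{unknowns} built from $m_0$ and its own $\varphi_\eta$ and $b_j$. By \eqref{injective}, Proposition \ref{prop_symbol} and compactness, there are finitely many $\eta_\alpha$ for which the system \eqref{sys1}--\eqref{sys2} for $m_0$ is elliptic at every point of $M$.

We apply Section \ref{sec_main} to the pairs $(m_n,m_n')$ with these parameters and suppress $n$. Let $u,Y_j$ be built from $m,\varphi,b_j$, and $u',Y_j'$ from $m',\varphi',w_j$. Both solve \eqref{sys1}--\eqref{sys2}. A bar denotes the primed quantity minus the unprimed one. All barred quantities vanish in $E$.

\emph{Step 1: the differences are $O(\eps_n)$.} We have $P\bar V_K=-(P'-P)V_K'$. The $k$th time derivative of the right hand side has $L^2$ norm at most $C\eps_n\norm{\p_t^kV_K'}_{C^2}$. Lemma \ref{lem_multiplier}, elliptic regularity, \eqref{interior} and Proposition \ref{prop_waves} give a constant $A$ such that
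\begin{equation}\label{Vbar}
\limsup_{n\to\infty}\ \eps_n^{-1}\sup_{0\le t\le T}\norm{\p_t^k\bar V_K}_{H^2}\le A^KK!,\qquad k\le K-17 .
\end{equation}

In particular $\p_t\bar V_K\to0$ uniformly when $K$ is large. Also $\bar\varphi\to0$ uniformly, because \eqref{def_phi} with $m$ in place of $m'$ reproduces $\varphi$. Hence $|w_1|$ is bounded below for large $n$. By \eqref{interior} and the implicit function theorem, $\varphi'$ and each $w_j$ are bounded in $C^5(M_1)$. It follows by interpolation that $u'\to u^0$ and $Y_j'\to Y_j^0$ in $C^3(M_1)$.

For $j\ge0$ and $K$ large we have
\[
w_j-b_j=\p_t^j\bar V_K(x,\varphi')+\bar\varphi\int_0^1\p_t^{j+1}V_K(x,\varphi+\theta\bar\varphi)\,d\theta .
\]
When $j=0$, the left hand side vanishes and the integral is close to $b_1\ne0$. So \eqref{Vbar} gives $\norm{\bar\varphi}_{H^2}\le C\eps_n$. Using the identity for $j\ge1$ with $K=j+25$, we then obtain, with a new constant $A$,
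\begin{equation}\label{Ybar}
\norm{\bar u}_{H^1}\le C\eps_n,\qquad\limsup_{n\to\infty}\eps_n^{-1}\norm{\bar Y_j}_{H^1}\le A^jj! .
\end{equation}

\emph{Step 2: compactness.} Subtracting the two copies of \eqref{sys1} gives
\[
F_1(u)\nabla\bar u=F_2(u)\bar Y_1-\big(F_1(u')-F_1(u)\big)\nabla u'+\big(F_2(u')-F_2(u)\big)Y_1' .
\]
By \eqref{Ybar}, the right hand side is $O(\eps_n)$ in $H^1$. The operator on the left is uniformly elliptic for large $n$, and $\bar u$ is supported in $\ol\Omega$. Hence $\norm{\bar u}_{H^2}\le C\eps_n$.

Along a subsequence, $\bar u/\eps_n\to\dot u$ strongly in $H^1$, and $\bar Y_j/\eps_n\to\dot Y_j$ weakly in $H^1$ for every $j$. The limit $\dot u$ is supported in $\ol\Omega$. It is nonzero, since $\norm{\bar m}_{H^1}=\eps_n$.

\emph{Step 3: the limit is analytic.} The functions $\dot u,\dot Y_j$ solve the linearization of \eqref{sys1}--\eqref{sys2} at $(u^0,Y_j^0)$, and $\norm{\dot Y_j}_{H^1}\le A^jj!$. Each application of elliptic regularity to this linear system gains one derivative and shifts $j$ by one. With Proposition \ref{prop_waves}(c), four applications give $\dot u\in C^3$ and $\norm{\dot Y_j}_{C^3}\le A^jj!$ for a larger $A$.

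The pairs $(u^0,\dot u)$ and $(Y_j^0,\dot Y_j)$ together solve a system of the form \eqref{sys1}--\eqref{sys2}. Its symbols are block triangular with injective diagonal blocks, so it is elliptic. By Proposition \ref{prop_analytic}, $\dot u$ is analytic in $M^\circ$. It has compact support, so $\dot u=0$. This is a contradiction.
\end{proof}

\appendix

\section{Nondegenerate tensors}\label{sec_algebra}

\begin{proof}[Proof of Proposition \ref{prop_symbol}]
Let $\lambda(\xi)=\rho H(\xi)^2$, and let $a(\xi)$ be a corresponding eigenvector of $\Gamma(\xi)$. We may assume that $O$ is connected, and we let $\tilde O$ be the open cone over it. We first claim that
\begin{equation}\label{claim}
\text{if $K(\xi)$ is a polynomial matrix and $K(\xi)a(\xi)=0$ in $\tilde O$, then $K=0$.}
\end{equation}
The columns of
\[
\operatorname{adj}(\lambda I-\Gamma)=\lambda^2I+\lambda\big(\Gamma-(\operatorname{tr}\Gamma)I\big)+\operatorname{adj}\Gamma
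\]
are multiples of $a$, so $K$ annihilates this matrix. By Definition \ref{def_nondeg}(i), the analytic functions $1,\lambda,\lambda^2$ on $\tilde O$ are linearly independent over $\R[\xi]$. The coefficient of $\lambda^2$ gives $K=0$. We draw two consequences.

(A) \emph{Let $X(\xi)a$ be a symmetric bilinear $\R^3$-valued function of $(\xi,a)$. If $X(\xi)a(\xi)$ is parallel to $a(\xi)$ for all $\xi\in O$, then $X=0$.} Indeed, $[\Gamma(\xi),X(\xi)]a(\xi)=0$ in $\tilde O$, so $[\Gamma,X]=0$ by \eqref{claim}. By irreducibility, $\Gamma(\xi)$ has distinct eigenvalues for almost all $\xi$. Therefore the matrix $X(\xi)$ is symmetric. So $X$ is a totally symmetric $3$-tensor, that is, the Hessian of a cubic form. It vanishes by Definition \ref{def_nondeg}(ii).

(B) \emph{If $\dot\bC(a(\xi)\otimes\xi)\xi=\dot\rho\,a(\xi)$ for all $\xi\in O$, then $\dot\bC=(\dot\rho/\rho)\bC$.} Indeed, let $S=\dot\bC-(\dot\rho/\rho)\bC$. By homogeneity and \eqref{claim}, the Christoffel matrix of $S$ vanishes. Thus $S_{ijkl}$ is antisymmetric in $(j,l)$. It is also symmetric in $(i,j)$, so it is zero.

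The hypotheses in (A) and (B) are linear conditions on finite dimensional spaces. Hence there are finitely many $\xi_\alpha\in O$ such that (A) and (B) remain true with $O$ replaced by $\{\xi_\alpha\}$.

Now suppose that \eqref{symbol} holds. Apply (A) to $X(\xi)a=\Gamma(\zeta)^{-1}\dot\bC(a\otimes\xi)\zeta$. By the first equation in \eqref{symbol}, we get $X=0$ and $\mu_\alpha=0$. The second equation and (B) then give $\dot\bC=(\dot\rho/\rho)\bC$. Finally $0=X(\zeta)=(\dot\rho/\rho)I$, so $\dot\rho=0$ and $\dot\bC=0$.
\end{proof}

\begin{Lemma}\label{lem_generic}
Every non-isotropic tensor of cubic symmetry satisfying \eqref{separated} is nondegenerate. The nondegenerate tensors form an open set whose complement is contained in a proper algebraic set.
\end{Lemma}

\begin{proof}
In the crystal axes, $\Gamma=C_{44}|\xi|^2I+\Gamma_0$, where
\[
\Gamma_0=\beta\,\xi\xi^t+\gamma\operatorname{diag}(\xi_1^2,\xi_2^2,\xi_3^2),\qquad\beta=C_{12}+C_{44},\quad\gamma=C_{11}-C_{12}-2C_{44}.
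\]
The tensor is isotropic exactly when $\gamma=0$. Condition \eqref{separated} at $(1,1,1)$ and $(1,0,0)$ gives $\beta>0$ and $\beta+\gamma>0$. We may work with $\Gamma_0$ in place of $\Gamma$.

If the characteristic polynomial of $\Gamma_0$ is reducible over $\mathbb C$, it has a root $q(\xi)$ that is a quadratic form. This root divides $\det\Gamma_0=\gamma^2(\gamma+3\beta)\xi_1^2\xi_2^2\xi_3^2\ne0$, so it is a monomial. Up to a permutation there are two cases.
\begin{itemize}
\item Suppose that $q=c\xi_1^2$. Evaluating at $(1,0,0)$ gives $c=\beta+\gamma$. But the eigenvalues at $(1,1,0)$ are $0$, $\gamma$ and $\gamma+2\beta$, and none of them equals $c$.
\item Suppose that $q=c\xi_1\xi_2$. Then $-q$ is also a root, by the symmetry $\xi_1\mapsto-\xi_1$. The third root is then $\operatorname{tr}\Gamma_0=(\beta+\gamma)|\xi|^2$, which is not a monomial.
\end{itemize}
This proves (i).

For (ii), the reflections $\xi_i\mapsto-\xi_i$ allow us to treat separately the forms $f=\xi_1\xi_2\xi_3$ and $f=\xi_1(c_1\xi_1^2+c_2\xi_2^2+c_3\xi_3^2)$.
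\begin{itemize}
\item At $\xi=(1,1,0)$, the Hessian of the first form maps $e_3$ to $(1,1,0)$. These are eigenvectors of $\Gamma_0$ with the distinct eigenvalues $0$ and $\gamma+2\beta$. So the two matrices do not commute.
\item For the second form, commutation at $e_2$ and $e_3$ gives $c_2=c_3=0$. Then $\beta\ne0$ gives $c_1=0$.
\end{itemize}

In general, (ii) fails when the linear map $f\mapsto[\nabla^2f,\Gamma]$ is not injective, which is an algebraic condition. Condition (i) fails when $\det(qI-\Gamma)=0$ for a real quadratic form $q$. Since $q$ is bounded in terms of $\Gamma$, this is a closed condition. For the same reason, the tensors that admit a complex $q$ form a closed algebraic set. By the example, both algebraic sets are proper.
\end{proof}

\end{document}
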